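\documentclass[11pt]{article}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[top=1in, bottom=1.25in, left=0.85in, right=0.85in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\inP}{\xrightarrow{\ \Pp\ }}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Cutoff for random Cayley graphs with few generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
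\maketitle

\begin{abstract}
We consider the random walk generated by $k$ independent uniform elements of an arbitrary group of order $n$, where $\log k=o(\log n)$.
We prove that it exhibits cutoff with high probability as soon as $k$ is large compared with $\log n/\log\log n$.
When the elements do not generate the group, convergence is measured on the subgroup that they generate.
In particular, cutoff to the uniform distribution holds for every group when $k-\log_2n\to\infty$, and this condition is optimal.
Cutoff for general groups was previously known for $k\ge2^{14}\log n$.
Throughout the range of the Aldous--Diaconis conjecture, we also give an explicit formula for the cutoff time, in terms of the indices and abelianisations of subgroups.
\end{abstract}

\section{Introduction}\label{sec:intro}

For many families of random walks on finite groups, the time needed to come within total variation distance $\varepsilon$ of equilibrium does not depend, to leading order, on $\varepsilon\in(0,1)$.
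This is the \textit{cutoff phenomenon}, which was discovered in the study of card shuffling \cite{DS81,AD86}; see \cite[Chapter~18]{LP17}.

Aldous and Diaconis \cite{AD85} predicted that cutoff is the generic behaviour.
Their conjecture concerns the walk generated by $k$ random elements of a group of order $n$, where $k/\log n\to\infty$ and $\log k/\log n\to0$.
It asserts that cutoff occurs with high probability, and at a time depending only on $n$ and $k$.
Zhu \cite[Theorem~1.2]{Zhu26} recently proved the first assertion for all finite groups, with the lower bound on $k$ relaxed to $k\ge2^{14}\log n$.
The cutoff time in that theorem is defined implicitly, through the expected entropy of the walk.
The second assertion was disproved by Hermon and Olesker-Taylor \cite{HOT19}.
Two questions remain: how few generators suffice, and how does the cutoff time depend on the group?

Answers were known for special classes of groups.
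Dou and Hildebrand \cite{DH96} and Roichman \cite{R96} showed that the mixing time is at most $(1+o(1))\log n/\log(k/\log n)$ in the range of the conjecture, and this bound is attained by abelian groups.
Wilson \cite{Wil97} treated $(\Z/2\Z)^d$ for smaller $k$.
Hermon and Olesker-Taylor \cite{HOT26} proved cutoff for all abelian groups when $k$ exceeds the minimal number of generators by a diverging amount, and Blachar, Hermon, and Salez \cite{BHS26} obtained a criterion for deterministic abelian walks.
For nilpotent groups, the walk has been compared with its image in the abelianisation by Hermon and Huang \cite{HH24} and by Hermon, Huang, and Salez \cite{HHS26}.
Huang and Rao \cite{HR25} treated dihedral groups, and also groups with an abelian subgroup of bounded index when $k/\log n\to\infty$.

In this paper, we address both questions for arbitrary finite groups.
Theorem~\ref{thm:main} gives cutoff whenever $k$ is large compared with $\log n/\log\log n$, and Theorem~\ref{thm:time} computes the cutoff time in a range that contains that of the conjecture.

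We first fix the setting.
Let $G$ be a group of order $n$, and write $\ell=\log n$, where logarithms are natural.
For a subgroup $K$, we denote its derived subgroup by $K'$ and its uniform measure by $u_K$.
Let $\Sigma=\{-1,1\}$ for the \textit{undirected walk} and $\Sigma=\{1\}$ for the \textit{directed walk}.
A \textbf{letter} is a pair $(i,\varepsilon)\in\{1,\dots,k\}\times\Sigma$, with \textit{index} $i$ and \textit{sign} $\varepsilon$.
Its value at $z\in G^k$ is the \textbf{step} $z_i^\varepsilon$, and the value $w(z)$ of a word $w$ is the product of the values of its letters.
We write $q_{z,m}$ for the law of $W(z)$, where $W$ is a uniformly random word of length $m$.
This is the law of the simple random walk on the Cayley graph after $m$ steps.
The continuous-time walk has law $p_{z,t}=\sum_me^{-t}(t^m/m!)\,q_{z,m}$ at time $t$.

Let $L_z$ be the normal closure in $\langle z\rangle$ of the elements $xy^{-1}$, where $x$ and $y$ are steps.
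The quotient $\langle z\rangle/L_z$ is cyclic, its order is the \textbf{period} of the walk, and $q_{z,m}$ is supported on the coset $z_1^mL_z$.
The walk is \textbf{ergodic} if $L_z=G$.
We measure the distance from the walk to its own equilibrium, by setting
\[
d_z(t)=\bigl\|q_{z,\lfloor t\rfloor}-u_{L_z}*q_{z,\lfloor t\rfloor}\bigr\|_{\TV}\qquad\text{or}\qquad d_z(t)=\bigl\|p_{z,t}-u_{\langle z\rangle}\bigr\|_{\TV}
\]
in discrete or continuous time, respectively.
This function is non-increasing, and for an ergodic walk it is the usual distance from $u_G$.

Let $Z$ be uniformly distributed on $G^k$.
Limits are taken along a sequence of groups with $n\to\infty$ and $k=k(G)$, and $C$ denotes an absolute constant that may change from line to line.
The walk \textbf{exhibits cutoff with high probability} at a deterministic time $\tau$ if
\[
d_Z\bigl((1-\delta)\tau\bigr)\inP1\qquad\text{and}\qquad d_Z\bigl((1+\delta)\tau\bigr)\inP0
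\]
for each fixed $\delta\in(0,1)$.
Our main result makes no assumption on the group, and does not require $Z$ to generate it.

\begin{theorem}\label{thm:main}
Let $G$ range over a sequence of finite groups of order $n\to\infty$, and suppose that
\begin{equation}\label{eq:range}
\frac{k\log k}{\log n}\to\infty\qquad\text{and}\qquad\frac{\log k}{\log n}\to0.
\end{equation}
Then the undirected and the directed walks exhibit cutoff with high probability, in discrete and continuous time.
\end{theorem}

The first condition in \eqref{eq:range} is equivalent to $k\log\log n/\log n\to\infty$.
In this range, cutoff in the usual sense therefore holds whenever the walk is ergodic with high probability.
In particular, the constant $2^{14}$ in Zhu's theorem can be replaced with the exact threshold.

\begin{corollary}\label{cor:threshold}
Suppose that $k-\log_2n\to\infty$ and $\log k/\log n\to0$.
Then, with high probability, both walks are ergodic and exhibit cutoff, in discrete and continuous time.
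\end{corollary}

The first condition cannot be weakened: if $G=(\Z/2\Z)^d$ and $k-d$ is bounded above, then the Cayley graph is disconnected with probability bounded away from zero.

Our second result locates the cutoff.
For a subgroup $K$ of $G$, let $a_K=\log|K/K'|$, and define the \textbf{algebraic time}
\begin{equation}\label{eq:time}
t_\circ=\max\Biggl\{\frac{\log n}{\log k},\ \max_{K\le G,\ a_K>0}\ \frac{a_K}{\log\bigl(2+k[G:K]/a_K\bigr)}\Biggr\}.
\end{equation}

\begin{theorem}\label{thm:time}
Suppose that $\log k/\log n\to0$ and $t_\circ=o(k)$, the latter being automatic if $k/\log n\to\infty$.
Then, with high probability, both walks are ergodic and exhibit cutoff at time $t_\circ$, in discrete and continuous time.
\end{theorem}

This replaces the second assertion of Aldous and Diaconis: the cutoff time depends on $G$ only through its order and the pairs $([G:K],|K/K'|)$.
It also shows that Zhu's entropic time is asymptotic to $t_\circ$ when $k/\log n\to\infty$.
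Only subgroups of index less than $\log n$ can affect \eqref{eq:time}.
For example, the symmetric group $S_N$ has cutoff at time $N\log N/\log k$ whenever $k/N\to\infty$ and $\log k=o(N\log N)$.

Both theorems rest on a study of the number $R_d(G)$ of irreducible complex representations of degree at most $d$.
Inducing linear characters shows that $R_d(G)\ge|K/K'|/d$ whenever $[G:K]\le d$, and we prove an approximate converse.

\begin{theorem}\label{thm:growth}
Fix $\varepsilon\in(0,1/2)$.
If $n$ is sufficiently large and $1\le d\le(\log n)^{1-\varepsilon}$, then every group $G$ of order $n$ satisfies
\[
R_d(G)\le\exp\bigl((\log n)^{1-\varepsilon/3}\bigr)\max_{[G:K]\le d}|K/K'|.
\]
\end{theorem}

Sabatini \cite{Sab21} and Jezernik \cite{Jez26} compared these two quantities for groups with a given number of generators.
Here the number of generators may be of order $\log n$, so we need a bound that does not involve it.

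One might hope that Theorem~\ref{thm:main} holds under the sole conditions $k\to\infty$ and $\log k/\log n\to0$.
This is false.

\begin{proposition}\label{prop:example}
There is a sequence of $2$-groups, with $k\sim\log_2\log\log n$, for which the undirected continuous-time walk does not exhibit cutoff with high probability at any deterministic time.
\end{proposition}

We do not know the smallest rate of growth of $k$ for which Theorem~\ref{thm:main} remains true.
In the example, $Z$ fails to generate $G$ with positive probability, and we leave open whether $k\to\infty$ suffices for walks that are ergodic with high probability.
We also do not estimate the cutoff window.

The proofs are independent of the results of \cite{Zhu26}, although, as there, the letters whose index occurs only once play a central role.
We permute these letters at random and estimate a collision probability, in the spirit of \cite{DH96,R96,HOT26}.
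The contribution of a representation decreases with its degree, and Theorem~\ref{thm:growth} converts the resulting bound into Theorem~\ref{thm:time}.
When the mixing time is at least of order $k$, we first find a normal subgroup $N$ of index $k^{o(1)}$ with few non-linear representations of small degree.
After $o(k)$ steps, the permutations have spread the walk evenly over the cosets of $N'$.
It remains to study $G/N'$, which has an abelian normal subgroup of small index, and there we combine entropy with Fourier analysis.

The paper is organised as follows.
Section~\ref{sec:reps} contains the group theory, including the proof of Theorem~\ref{thm:growth}.
In Section~\ref{sec:words}, we analyse the reordering of a word, and in Section~\ref{sec:abelian} we treat groups with a large abelian normal subgroup.
The remaining results are deduced in Section~\ref{sec:proof}.

\section{Representations of small degree}\label{sec:reps}

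In this section, $n$ is sufficiently large.
We show that every irreducible representation of small degree has abelian image on one of a short list of normal subgroups of small index.

We use Clifford theory, the fact that irreducible representations of nilpotent groups are induced from linear characters, and the following two theorems.
\begin{enumerate}
\item[(J)] For $D\ge2$, a finite subgroup of $\mathrm{GL}_d(\mathbb C)$ with $d\le D$ has an abelian normal subgroup of index at most $D^{CD}$.
This follows from Collins' form of Jordan's theorem \cite{Col07}, which gives the bound $(d+1)!$ for $d\ge71$ and relies on the classification of finite simple groups.
\item[(IP)] A finite nilpotent group whose irreducible representations have degree at most $b$ has an abelian subgroup of index at most $b^4$.
This is a theorem of Isaacs and Passman for $p$-groups \cite[Theorem~12.26]{Isa76}, and it extends to direct products.
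\end{enumerate}

We begin with two counting lemmas.

\begin{lemma}\label{lem:subgroups}
Let $A$ be a subgroup of index $j$ in a finite group $\Gamma$, and let $D\ge2$.
Then at most $j^{C\log D}$ subgroups of index at most $D$ contain $A$.
\end{lemma}

\begin{proof}
We may assume that $j\ge2$.
Let $K$ be such a subgroup, and adjoin independent uniform elements of $K$ to $A$.
Until $K$ is generated, each new element at least doubles the order with probability at least $1/2$.
Hence $s=\lceil4\log_2j\rceil$ elements suffice with probability at least $1/2$.
It follows that $A$ and $s$ uniform elements of $\Gamma$ generate exactly $K$ with probability at least $D^{-s}/2$, so there are at most $2D^s$ such subgroups.
\end{proof}

\begin{lemma}\label{lem:central}
Let $Y$ be a central subgroup of index $j$ in a finite group $K$, and let $D\ge2$.
Then $R_D(K)\le j^{C\log D}|K/K'|$.
In particular, $|Y|\le j^{C\log j}|K/K'|$.
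\end{lemma}

\begin{proof}
An irreducible representation $\sigma$ acts on $Y$ through a linear character $\chi$.
Each $\chi$ arises from at most $j$ representations, and at most $|K/K'|$ characters of $Y$ have a given restriction to $Y\cap K'$.
It therefore suffices to count these restrictions when $\deg\sigma\le D$.

For each prime $p$, fix a Sylow $p$-subgroup $P$, and let $j_p=[P:Y\cap P]$, so that $\prod_pj_p=j$.
The transfer $K\to P/P'$ is trivial on $K'$ and maps $y\in Y\cap P$ to $y^{[K:P]}P'$.
Hence $Y\cap P'$ is the Sylow $p$-subgroup of $Y\cap K'$.
An irreducible constituent of $\sigma|_P$ is induced from a linear character of a subgroup $P_0$ of index at most $D$.
Since $Y\cap P$ acts by scalars, it lies in $P_0$, and $\chi$ is trivial on $Y\cap P_0'$.
By Lemma~\ref{lem:subgroups}, there are at most $j_p^{C\log D}$ possibilities for $P_0$.

Suppose that $P_0\le P_1<P_2\le P$ with $[P_2:P_1]=p$, and let $x\in P_2\setminus P_1$.
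Then $y\mapsto[y,x]P_1'$ is a homomorphism from $P_1/(Y\cap P)$ onto $P_2'/P_1'$, so $[P_2':P_1']\le j_p$.
Thus $[P':P_0']\le j_p^{\log_2D}$, and $\chi$ has at most $j_p^{C\log D}$ possible restrictions to $Y\cap P'$.
Taking the product over $p$ proves the first bound.
The second follows because every character of $Y$ arises from a representation of degree at most $j$.
\end{proof}

A group may have very many subgroups of small index.
The next lemma shows that a few random elements reveal most of the derived subgroup of each of them.
The use of a short fingerprint is analogous to the container method \cite{KW82}.

\begin{lemma}\label{lem:fingerprint}
Let $F$ be a nilpotent group of order at most $n$, let $D\ge2$, and let $1\le\theta\le\ell^{1/3}$.
There is a family of at most $D^{C\ell/\theta}$ subgroups of $F$, each of index at most $De^{C\theta}$, such that for every normal subgroup $K$ of index at most $D$, some member $B$ satisfies $B'\le K'$.
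\end{lemma}

\begin{proof}
Let $r=\lceil\ell/\theta\rceil$, $h=\lceil8\theta\rceil$, and $b=2^h$.
For $x\in F^r$, let $M(x)$ be the normal closure in $F$ of the commutators $[x_i,x_j]$.
Call $x$ \textit{good} if $F/M(x)$ has an abelian subgroup of index at most $Db^4$, and in that case let $B(x)$ be the preimage of one such subgroup.
If $x\in K^r$ is good, then $B(x)'\le M(x)\le K'$.

We claim that a uniform element $x$ of $K^r$ is good with probability at least $1/2$.
Let $\sigma$ be an irreducible representation of $K$ of degree greater than $b$.
Then every abelian subgroup of $\Gamma=\sigma(K)$ has index greater than $b$.
Let $C_i$ be the centraliser in $\Gamma$ of $\sigma(x_1),\dots,\sigma(x_{i-1})$.
Let $E_i=C_i$ if $[\Gamma:C_i]>b$, and let $E_i$ be the centre of $C_i$ otherwise.
In both cases, $E_i$ has index greater than $b$ and is determined by $x_1,\dots,x_{i-1}$.
Suppose that $\sigma$ is trivial on $M(x)$, so that $\sigma(x_i)\in C_i$ for all $i$.
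If $\sigma(x_i)\notin E_i$, then $[\Gamma:C_i]\le2^h$ and $C_{i+1}\ne C_i$, which can happen for at most $h+1\le r/2$ values of $i$.
Hence $\sigma$ is trivial on $M(x)$ with probability at most $2^rb^{-r/2}\le2^{-3\ell}\le n^{-2}$.
By a union bound, with probability at least $1/2$, all irreducible representations of $K/M(x)$ have degree at most $b$.
The claim now follows from~(IP).

Thus a uniform element of $F^r$ is good and lies in $K^r$ with probability at least $D^{-r}/2$.
As $F$ has at most $n^{\log_2n}$ subgroups, a sample of $\lceil4\ell^2D^r\rceil$ uniform elements contains, with positive probability, such an element for every $K$.
We take the subgroups $B(x)$ for the good elements $x$ of such a sample.
\end{proof}

We can now treat arbitrary groups.

\begin{proposition}\label{prop:containers}
Let $2\le D\le\ell$ and $1\le\theta\le\ell^{1/3}$.
There is a family $\mathcal A$ of normal subgroups of $G$ with
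\[
\log|\mathcal A|\le C(D+\ell/\theta)\log^4\ell\qquad\text{and}\qquad\log[G:A]\le CD\theta\log^2\ell\quad\text{for }A\in\mathcal A,
\]
such that, for every irreducible representation $\rho$ of degree at most $D$, the group $\rho(A)$ is abelian for some $A\in\mathcal A$.
\end{proposition}

\begin{proof}
We construct $A$ from $\rho$ in three stages, and count the possible outcomes of each stage.

\textit{A nilpotent subgroup.}
By (J), the group $\rho(G)$ has an abelian normal subgroup $T$ of index at most $J=D^{CD}$.
Let $F$ be the preimage in $G$ of the Fitting subgroup of $\rho(G)$, so that $T\le\rho(F)$ and $[G:F]\le J$.
The Fitting subgroup is the intersection of the centralisers of the chief factors.
By the Jordan--H\"older theorem, $F$ is therefore an intersection of centralisers of factors of one fixed chief series of $G$.
This series has at most $\log_2n$ factors, and at most $\log_2J$ of them are needed.
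Hence there are at most $\exp(CD\log^2\ell)$ possibilities for $F$.

\textit{A subgroup with an eigenvector.}
The restriction $\rho|_F$ factors through the largest nilpotent quotient $\bar F$ of $F$.
One of its irreducible constituents is induced from a linear character of a subgroup $K\le\bar F$ of index at most $D$, so $K'$ fixes a non-zero vector.
Choose a chain $\bar F=K_0>\dots>K_a=K$ of successive maximal subgroups, so that $K_i'\le K_{i+1}$ and $a\le\log_2D$.

Let $B_0=\bar F$, and suppose that $B_i\le\bar F$ satisfies $B_i'\le K_i'$.
Then $B_i\cap K_{i+1}$ contains $B_i'$, so it is normal in $B_i$, and its index is at most $D$.
Lemma~\ref{lem:fingerprint} provides $B_{i+1}\le B_i$ with $B_{i+1}'\le K_{i+1}'$, in a family that depends only on $B_i$.
Let $B$ be the preimage of $B_a$ in $F$.
Then $\log[F:B]\le C\theta\log^2\ell$, and, given $F$, there are at most $\exp(C(\ell/\theta)\log^2\ell)$ possibilities for $B$.
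The space of vectors fixed by $\rho(B)'$ is non-zero and $B$-invariant, so $\rho(B)$ has a common eigenvector.

\textit{A normal subgroup.}
Let $A$ be the largest normal subgroup of $G$ contained in $B\ker\rho$.
Since $B\le B\ker\rho\le F$, Lemma~\ref{lem:subgroups} leaves at most $\exp(C\theta^2\log^4\ell)$ possibilities for $A$, given $F$ and $B$, and $\theta^2\le\ell/\theta$.
The normal subgroup $\rho(A)$ has a common eigenvector, so it is abelian by Clifford's theorem.
Finally, let $f=[T:T\cap\rho(B)]\le[F:B]$.
The subgroup $T^f$ of $f$th powers is normal in $\rho(G)$ and lies in $\rho(B)$, so its preimage lies in $A$.
As $T$ is diagonalisable, it is generated by at most $D$ elements.
Hence $[G:A]\le Jf^D$, which gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Apply Proposition~\ref{prop:containers} with $D=\ell^{1-\varepsilon}$ and $\theta=\ell^{\varepsilon/2}$.
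Then $\log|\mathcal A|$ and $\log[G:A]$ are at most $\ell^{1-\varepsilon/2+o(1)}$.
Let $\rho$ be irreducible of degree at most $d$, and choose $A\in\mathcal A$ with $\rho(A)$ abelian.
By Clifford theory, $\rho$ is induced from an irreducible representation $\sigma$ of a subgroup $K\ge A$ of index at most $d$, where $\sigma(A)$ consists of scalars.
Thus $\sigma$ is a representation of $K/[A,K]$, in which the image of $A$ is central.
By Lemmas~\ref{lem:subgroups} and~\ref{lem:central}, there are at most $[G:A]^{C\log D}$ choices for $K$, and then at most $[G:A]^{C\log D}|K/K'|$ choices for $\sigma$.
\end{proof}

The last result of this section selects a normal subgroup whose non-linear representations are negligible.
Its proof uses the measuring argument of Chermak and Delgado \cite{CD89}.

\begin{proposition}\label{prop:normal}
Let $\lambda>0$ satisfy $\ell/\lambda=o(\log\ell)$.
Then $G$ has a normal subgroup $N$ of index $\ell^{o(1)}$ such that
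\[
\sum_{\sigma:\ \deg\sigma\ge2}(\deg\sigma)^{2-2\lambda}=o\bigl(|N/N'|\bigr),
\]
where the sum is over the irreducible representations of $N$.
\end{proposition}

\begin{proof}
Choose $N$ to maximise $|N|^\lambda|N/N'|$ among the normal subgroups of $G$.
Comparison with $G$ shows that $[G:N]\le D_0$, where $D_0=e^{\ell/\lambda}=\ell^{o(1)}$.
Since $\lambda\ge\ell/\log\ell$, it suffices to prove that
\begin{equation}\label{eq:zeta}
\sum_\sigma(\deg\sigma)^{2-\lambda}\le\exp(\ell^{4/5})\,|N/N'|.
\end{equation}
The representations of degree greater than $D_0$ contribute at most $nD_0^{-\lambda}=1$.
Every other $\sigma$ occurs in the restriction of an irreducible representation of $G$ of degree at most $D_0^2$.
Apply Proposition~\ref{prop:containers} with $D=2D_0^2$ and $\theta=\ell^{1/4}$, and intersect each member of $\mathcal A$ with $N$.
Then $\log|\mathcal A|\le\ell^{3/4+o(1)}$ and $\log[G:A]\le\ell^{1/4+o(1)}$.
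Each such $\sigma$ lies over a linear character of some $A\in\mathcal A$, whose stabiliser $K$ in $N$ has index at most $\deg\sigma$.
At most $[N:A]$ representations lie over a given character.
For $A\le K\le N$, let $X(K)$ be the group of linear characters of $A$ fixed by $K$, and let $\phi_A(K)=|K|^\lambda|X(K)|$.
Counting the subgroups $K$ by Lemma~\ref{lem:subgroups}, we see that the left-hand side of \eqref{eq:zeta} is at most
\[
1+\exp\bigl(\ell^{3/4+o(1)}\bigr)\,|N|^{-\lambda}\max_{A,K}\phi_A(K).
\]

Fix $A$.
We have $X(\langle K_1,K_2\rangle)=X(K_1)\cap X(K_2)$ and $X(K_1\cap K_2)\supseteq X(K_1)X(K_2)$, so
\[
\phi_A(K_1\cap K_2)\,\phi_A(\langle K_1,K_2\rangle)\ge\phi_A(K_1)\,\phi_A(K_2).
\]
Hence the maximisers of $\phi_A$ are closed under intersection.
They are permuted by conjugation, so the smallest one, $K_0$, is normal in $G$.
Now $|X(K_0)|=|A/[A,K_0]|$, and Lemma~\ref{lem:central}, applied to $K_0/[A,K_0]$, bounds this by $\exp(\ell^{1/2+o(1)})|K_0/K_0'|$.
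By the choice of $N$, it follows that $\phi_A(K_0)\le\exp(\ell^{1/2+o(1)})|N|^\lambda|N/N'|$, which proves \eqref{eq:zeta}.
\end{proof}

\section{Reordering the letters of a word}\label{sec:words}

In this section, we prove the estimates behind Theorem~\ref{thm:time}, and we reduce Theorem~\ref{thm:main} to groups with a large abelian normal subgroup.

For random elements $g$ and $g'$ of a finite group $\Gamma$, the character of the regular representation gives
\begin{equation}\label{eq:collision}
|\Gamma|\,\Pp(g=g')=\sum_\sigma\deg\sigma\;\E\tr\sigma(gg'^{-1}),
\end{equation}
where $\sigma$ runs over the irreducible representations.
We evaluate the terms by the classical expansion that underlies Frobenius' formula for products of commutators.

\begin{lemma}\label{lem:shuffle}
Let $c_0,\dots,c_r\in\Gamma$ be fixed, and let $b_1,\dots,b_r$ be independent uniform elements of $\Gamma$.
Partition $\{1,\dots,r\}$ into classes of sizes $r_1,r_2,\dots$, and let $\pi$ and $\pi'$ be independent uniform permutations preserving each class, independent of the $b_j$.
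Let $g_\pi=c_0b_{\pi(1)}c_1\cdots b_{\pi(r)}c_r$.
Then every irreducible representation $\sigma$ of degree $d$ satisfies
\[
\bigl|\E\tr\sigma(g_\pi g_{\pi'}^{-1})\bigr|\le d\prod_i\prod_{j=1}^{r_i}\Bigl(\frac1d+\frac{1-1/d}{j}\Bigr).
\]
\end{lemma}

\begin{proof}
We may take $\sigma$ to be unitary, and, after relabelling the $b_j$, we may replace the pair $(\pi,\pi')$ with $(\mathrm{id},\pi)$.
The trace is the sum of
\[
\prod_{j=0}^r\sigma(c_j)_{x_jy_j}\,\overline{\sigma(c_j)_{x_j'y_j'}}\ \prod_{j=1}^r\sigma(b_j)_{y_{j-1}x_j}\,\overline{\sigma(b_{\pi(j)})_{y_{j-1}'x_j'}}
\]
over all matrix indices with $x_0=x_0'$ and $y_r=y_r'$.
By Schur orthogonality, averaging over the $b_j$ replaces the second product with $d^{-r}$ times the indicator that $y_{j-1}'=y_{\pi(j)-1}$ and $x_j'=x_{\pi(j)}$ for all $j$.
Form a graph on the symbols $x_j,y_j,x_j',y_j'$, with edges $x_jy_j$ and $x_j'y_j'$, and with one edge for each of these equalities.
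The graph is a disjoint union of cycles, say $\gamma$ in number.
Summing over the indices on a cycle gives the trace of a unitary matrix, so the average has modulus at most $d^{\gamma-r}$.

Start with the edges $x_jy_j$, $x_j'y_j'$, and $x_0x_0'$, and reveal $\pi(1),\dots,\pi(r)$ in order.
At stage $j$, we add first $y_{j-1}'y_{\pi(j)-1}$ and then $x_j'x_{\pi(j)}$.
The first edge closes a cycle for at most one value of $\pi(j)$.
The second never does, because $\{x_j',y_j'\}$ is still a component.
The last edge $y_ry_r'$ closes one cycle.
In the $i$th class, the number of values available for $\pi(j)$ runs through $r_i,\dots,1$.
Hence $\E\,d^\gamma\le d\prod_i\prod_{j\le r_i}(1+(d-1)/j)$, and the lemma follows.
\end{proof}

Following \cite{Zhu26}, we call a position of a word a \textbf{singleton position} if its index occurs nowhere else in the word.
A uniform word of length $m$ has at most $m^2/k$ other positions on average.
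If $m=o(k)$, then it has $(1-o(1))m$ singleton positions with high probability.

\begin{lemma}\label{lem:upper}
Suppose that $\log k=o(\ell)$ and $t_\circ=o(k)$.
Fix $\delta\in(0,1)$, and let $m=\lceil(1+\delta)t_\circ\rceil$.
Then $\E\|q_{Z,m}-u_G\|_{\TV}\to0$.
\end{lemma}

\begin{proof}
Note that $t_\circ\to\infty$ and $t_\circ\le\ell/\log2$, so $m\le3\ell$ for large $n$.
Condition on the set of singleton positions of $W$ and on the letters at the other positions.
We may assume that the number $r$ of singleton positions is at least $(1+\delta/2)t_\circ$.
Let $U$ be the set of indices that do not occur at the other positions.
The indices at the singleton positions form a uniform sequence of $r$ distinct elements of $U$.
We generate their signs by attaching an independent uniform sign $\varepsilon_i\in\Sigma$ to each $i\in U$, and we condition on these signs as well.
The elements $b_i=Z_i^{\varepsilon_i}$ with $i\in U$ are independent and uniform, given the other generators.

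Let $\mu$ be the law of $W(Z)$ given these data and $Z$, and let $g$ and $g'$ be two conditionally independent samples from $\mu$.
If the corresponding sequences use different sets of indices, then some $b_i$ occurs exactly once in $gg'^{-1}$, which is therefore uniform.
They use the same set with probability $\binom{|U|}{r}^{-1}\le r!\,(2/k)^r$, and then Lemma~\ref{lem:shuffle} applies with a single class.
By the Cauchy--Schwarz inequality and \eqref{eq:collision},
\begin{equation}\label{eq:ltwo}
4\,\E\|\mu-u_G\|_{\TV}^2\le n\,\Pp(g=g')-1\le\sum_{\rho\ne1}(\deg\rho)^2\Bigl(\frac{2(1+r/\deg\rho)}{k}\Bigr)^r.
\end{equation}

Let $\varepsilon=\delta/10$.
The terms with $\deg\rho\ge rk^{-\varepsilon}$ contribute at most $n(4k^{\varepsilon-1})^r$, which tends to zero since $r\log k\ge(1+\delta/2)\ell$.
Consider a degree $d<rk^{-\varepsilon}$.
Then $k^\varepsilon<r\le3\ell$, so $t_\circ\ge\ell/\log k\ge\ell^{1-o(1)}$, and $d\le r^{1-\varepsilon}\le\ell^{1-\varepsilon/2}$.
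If $[G:K]\le d$, then \eqref{eq:time} implies that $a_K\le t_\circ\log(2+kd/t_\circ)$; this is clear if $a_K\le t_\circ$, and otherwise we replace $a_K$ with $t_\circ$ inside the logarithm.
By Theorem~\ref{thm:growth}, the terms of degree $d$ therefore contribute at most
\[
d^2e^{o(t_\circ)}\Bigl(2+\frac{kd}{t_\circ}\Bigr)^{t_\circ}\Bigl(\frac{4r}{kd}\Bigr)^r\le e^{-\delta t_\circ/4}
\]
for large $n$, because $k/t_\circ\to\infty$ and $(1+\delta/2)t_\circ\le r\le3t_\circ$.
Summing over $d\le r$, we find that \eqref{eq:ltwo} tends to zero.
Since $q_{Z,m}$ is the average of $\mu$ over the data, the lemma follows.
\end{proof}

The matching lower bound holds for every choice of generators.
Let $V_z(m)$ be the set of values at $z$ of the words of length at most $m$.

\begin{lemma}\label{lem:ball}
Suppose that $k\to\infty$ and $\log k=o(\ell)$.
Then $\max_z|V_z(m)|=o(n)$ in each of the following cases:
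\begin{enumerate}
\item[(i)] $t_\circ=o(k)$, and $m\le(1-\delta)t_\circ$ for some fixed $\delta>0$;
\item[(ii)] $m=o(t_\circ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t_\circ=\ell/\log k$, then we use the bound $|V_z(m)|\le2(2k)^m$.
Otherwise, the maximum in \eqref{eq:time} is attained by a subgroup $K$, of index $d$, say.
A word traces a path in the Schreier graph of the right cosets of $K$, which has at most $2kd$ labelled directed edges.
Its value is a product of Schreier generators of $K$, one for each edge traversed, followed by the representative of the final coset.
Hence $K'w(z)$ is determined by the final coset and the number of traversals of each edge, and
\[
\frac{|V_z(m)|}n\le\binom{2kd+m}{m}e^{-a_K}.
\]
Let $x=kd/a_K$ and $y=\log(2+x)$, so that $a_K=t_\circ y\to\infty$ and $kd=t_\circ xy$.
Writing $m=\beta t_\circ$ with $0<\beta\le1$, we obtain
\[
\log\binom{2kd+m}{m}\le m\log\Bigl(e+\frac{2exy}\beta\Bigr)\le\beta t_\circ\Bigl(y+\log y+\log\frac1\beta+C\Bigr).
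\]
In case~(i), we have $y\to\infty$, and this is at most $(1-\delta+o(1))a_K$.
In case~(ii), it is $o(a_K)$.
\end{proof}

Next, we use only those permutations that preserve the path of the walk in a small quotient.

\begin{proposition}\label{prop:reduction}
Suppose that $\ell=o(k\log k)$ and $k=O(\ell)$.
Then there are a normal subgroup $N$ of index $k^{o(1)}$ and an integer $m=o(k)$ such that $\E\|q_{Z,m}-u_{N'}*q_{Z,m}\|_{\TV}\to0$.
\end{proposition}

\begin{proof}
Let $\lambda=(k\ell/\log k)^{1/2}$.
Since $\log k\sim\log\ell$, we have $\lambda=o(k)$, $\lambda=k^{1-o(1)}$, and $\ell/\lambda=o(\log k)$.
Let $N$ be given by Proposition~\ref{prop:normal}, and let $m=\lceil4\lambda\rceil$.
Let $Q=G/N$, and fix a section $s\colon Q\to G$ with $s(1)=1$.

Condition on $W$, on the images of all the generators in $Q$, and on the generators whose indices occur more than once.
We may assume that $W$ has $r\ge7\lambda/2$ singleton positions.
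Let $y_j\in Q$ be the image of the walk after $j$ steps, and let $b_j=s(y_{j-1})W_j(Z)s(y_j)^{-1}\in N$, where $W_j$ is the $j$th letter.
Then $W(Z)=b_1\cdots b_m\,s(y_m)$.
The $b_j$ at the singleton positions are independent and uniform on $N$, and the others are fixed.

Put two singleton positions in the same class if they have the same pair $(y_{j-1},y_j)$, and permute the letters within each class by a uniform permutation $\pi$.
This preserves the path $(y_j)$ and the singleton positions, so the new word is again uniformly distributed, given $Z$.
Its value is $g_\pi s(y_m)$, with $g_\pi\in N$ as in Lemma~\ref{lem:shuffle}.
The law $\mu$ of this value, given $W$ and $Z$, is supported on a single coset of $N'$.
Each linear character of $N$ contributes $1$ to \eqref{eq:collision}, so
\[
4\,\E\|\mu-u_{N'}*\mu\|_{\TV}^2\le|N'|\,\Pp(g_\pi=g_{\pi'})-1=\frac1{|N/N'|}\sum_{\deg\sigma\ge2}\deg\sigma\;\E\tr\sigma(g_\pi g_{\pi'}^{-1}).
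\]
Every factor in the product of Lemma~\ref{lem:shuffle} is at most $1$.
At least $r-|Q|^2\sqrt k\ge3\lambda$ of them have $j\ge\sqrt k$, and for $d\ge2$ these are at most $1/d+k^{-1/2}\le\max\{d^{-2/3},2k^{-1/4}\}$.
The last sum is therefore at most
\[
\sum_{\deg\sigma\ge2}(\deg\sigma)^{2-2\lambda}+n\bigl(2k^{-1/4}\bigr)^{3\lambda}=o\bigl(|N/N'|\bigr).
\]
Averaging over $W$ completes the proof.
\end{proof}

\section{Groups with a large abelian normal subgroup}\label{sec:abelian}

In this section, we work in discrete time, and we assume that $G$ has an abelian normal subgroup $A$, with quotient $Q$, such that
\begin{equation}\label{eq:virtual}
k\to\infty,\qquad|Q|=k^{o(1)},\qquad\text{and}\qquad\log|G|=o(k\log k).
\end{equation}
We say that the walk is \textbf{confined} until time $t$ if there are sets $S_z\subseteq G$ with $|S_Z|/|L_Z|\inP0$ and $\min_{m\le t}q_{Z,m}(S_Z)\inP1$.
Our aim is to prove the following.

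\begin{proposition}\label{prop:virtual}
Under \eqref{eq:virtual}, there are deterministic times $\tau\ge0$ such that, for each fixed $\delta\in(0,1)$:
\begin{enumerate}
\item[(i)] $d_Z\bigl((1+\delta)\tau+\delta k\bigr)\inP0$;
\item[(ii)] along any subsequence on which $\liminf\tau/k>0$, the walk is confined until time $(1-\delta)\tau$.
\end{enumerate}
\end{proposition}

We will repeatedly use the following inequality.
If $M$ is a normal subgroup of a finite group and $\bar z$ is the image of $z$ modulo $M$, then
\begin{equation}\label{eq:quotient}
d_{\bar z}(m)\le d_z(m)\le d_{\bar z}(m)+2\|q_{z,m}-u_M*q_{z,m}\|_{\TV}.
\end{equation}
Indeed, $L_z$ maps onto $L_{\bar z}$, so $d_{\bar z}(m)$ is the distance between $u_M*q_{z,m}$ and $u_M*u_{L_z}*q_{z,m}$, and $u_M$ commutes with every measure.
The last term in \eqref{eq:quotient} is non-increasing in $m$.

We first compare the walk with two walks on $A$.
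Write $A$ additively, as a module over $\Lambda=\Z Q$, and fix a section $s\colon Q\to G$ with $s(1)=1$.
Then $Z_i=a_i\,s(\bar Z_i)$, where $\bar Z_i\in Q$, and where the $a_i$ are independent uniform elements of $A$, independent of $\bar Z$.
For $r\in Q$, the \textbf{class} $C_r=\{i:\bar Z_i=r\}$ has size $k_r$.
By the Chernoff bound, with high probability every $k_r$ lies within a factor $1\pm k^{-1/3}$ of $k/|Q|$.
We condition on such a value of $\bar Z$, and all the estimates below are uniform in it.
Let
\[
b=|\Sigma||Q|^2,\qquad\Delta=(|Q|\log k)^2,\qquad\text{and}\qquad R=100\,|G|^{2/k},
\]
each of which is $k^{o(1)}$.

A \textbf{colour} is one of the $b$ triples $c=(g,r,\varepsilon)\in Q\times Q\times\Sigma$.
A step with index $i\in C_r$ has colour $(g,r,1)$ if its sign is $1$ and it moves from the coset $g$ to $gr$.
It has colour $(g,r,-1)$ if its sign is $-1$ and it moves from $gr$ to $g$.
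Write the position of the walk as $y\,s(g')$ with $y\in A$.
A step of colour $(g,r,\varepsilon)$ then adds to $y$ the element $\varepsilon ga_i$, together with a constant that depends only on the colour.

Let $\mu_c$ be the law of $\varepsilon ga_i$ for a uniform index $i\in C_r$.
For a vector $\bfm=(m_c)$ of non-negative integers, let $\mu_\bfm$ be the convolution of the measures $\mu_c^{*m_c}$.
Given the numbers $\bfm$ of steps of each colour and the final coset, the law of the walk is a right translate of $\mu_\bfm$.
Let $\mu$ be the convolution of all the $\mu_c$, and let $A_0$ be the submodule generated by the differences $a_i-a_{i'}$ with $i$ and $i'$ in the same class.
Then $\mu^{*j}$ is supported on a coset of $A_0$.
Writing $\Ent$ for the entropy, we define the non-negative and non-increasing \textbf{deficit}
\[
D_j=\log|A_0|-\Ent(\mu^{*j}).
\]

The second walk does not involve $\bar Z$.
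Let $\nu_m$ be the law, given the $a_i$, of a sum of $m$ independent elements $\varepsilon ga_i$, with $\varepsilon\in\Sigma$, $g\in Q$, and $i\le k$ uniform.
Giving such an element the colour $(g,\bar Z_i,\varepsilon)$, we see that $\nu_m$ is also a mixture of the measures $\mu_\bfm$.

For this walk and for the walk on $G$, the $j$th step has each colour with probability $(1+o(1))/b$, conditional on the first $j-2$ steps.
We apply the Chernoff bound separately to the odd and the even steps.
For fixed $\delta>0$ and $m\ge\sqrt k$, it shows that, after $m$ steps,
\begin{equation}\label{eq:counts}
\Pp\bigl(|m_c-m/b|\le\delta m/b\text{ for all }c\bigr)\ge1-k^{-3}.
\end{equation}
Convolution does not decrease entropy, and $\E\,\Ent(\mu_\bfm)\le\Ent(\nu_m)\le\E\,\Ent(\mu_\bfm)+b\log(m+1)$, where the expectation is over $\bfm$.
Since $\log|G|\le k^2$, it follows that, for $\sqrt k\le m\le k^3$,
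\begin{equation}\label{eq:sandwich}
D_{\lceil(1+\delta)m/b\rceil}-C\Delta\le\log|A_0|-\Ent(\nu_m)\le D_{\lfloor(1-\delta)m/b\rfloor}+1.
\end{equation}

For a character $\chi$ of $A$, we have $|\widehat\mu(\chi)|^2\le e^{-\En(\chi)}$, where
\begin{equation}\label{eq:energy}
\En(\chi)=\sum_c\bigl(1-|\widehat\mu_c(\chi)|^2\bigr)=|\Sigma|\sum_{r\in Q}\frac1{k_r^2}\sum_{i,i'\in C_r}\sum_{g\in Q}\bigl(1-\re\chi(ga_i-ga_{i'})\bigr).
\end{equation}
The \textbf{pattern} of an index $i$ is the character $\theta_i\colon\eta\mapsto\chi(\eta a_i)$ of the additive group $\Lambda$.
In each class $C_r$, choose a most frequent pattern, and let $w_r$ be the number of indices with a different pattern.
Let $w(\chi)=\sum_rw_r$, which vanishes exactly when $\chi$ is trivial on $A_0$.
The number $P_r$ of ordered pairs in $C_r$ with distinct patterns satisfies
\begin{equation}\label{eq:pairs}
P_r\ge\max\{w_rk_r,\ 2w_r(k_r-w_r)\}.
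\end{equation}

\begin{lemma}\label{lem:order}
With high probability, $A/A_0$ has exponent at most $R$, and every character $\chi$ of $A$ satisfies
\begin{equation}\label{eq:gap}
\En(\chi)\ge\min\Bigl\{k^{-1/2},\ \frac{w(\chi)}{kR^2}\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\En(\chi)\le k^{-1/2}$.
By the terms with $g=1$ in \eqref{eq:energy}, each class $C_r$ contains an index $i_r$ such that $1-\re\chi(a_i-a_{i_r})\le3k^{-1/2}$ for at least two thirds of the indices $i\in C_r$.
In total, this inequality holds for at least $k/2$ indices other than the $i_r$.
If $\chi$ has order greater than $R$, then these events are independent given the $a_{i_r}$, and each has probability at most $1/R+Ck^{-1/4}\le2/R$.
The probability that such a character exists is therefore at most
\[
|G|\,k^{|Q|}\,2^k\,(2/R)^{k/2}=k^{|Q|}(2/25)^{k/2}\to0.
\]
Hence, with high probability, every $\chi$ with $\En(\chi)\le k^{-1/2}$ has order at most $R$.
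This includes the characters of $A/A_0$.
For such $\chi$, each non-zero term $1-\re\chi(\cdot)$ is at least $8/R^2$, and \eqref{eq:gap} follows from \eqref{eq:pairs}.
\end{proof}

From now on, we work on the event of Lemma~\ref{lem:order}.
The next lemma shows that the walk modulo $A_0$ mixes quickly.
We use the standard bound \cite{DSC93} that a symmetric walk on a finite group has spectral gap at least $\beta/\gamma^2$ if it gives mass at least $\beta$ to each element of a symmetric generating set of diameter $\gamma$.

\begin{lemma}\label{lem:top}
The subgroup $A_0$ is normal in $G$ and contained in $L_Z$.
The image of the walk in $G/A_0$ is at distance $o(1)$ from its equilibrium after $\sqrt k$ steps.
\end{lemma}

\begin{proof}
As $A_0$ is a submodule, it is normal.
For $i$ and $i'$ in the same class, we have $a_i-a_{i'}=Z_iZ_{i'}^{-1}\in L_Z$.
Since $L_Z$ is normal in $\langle Z\rangle$, which maps onto $Q$, it contains $A_0$.

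We now work in $G/A_0$, and write $\bar A=A/A_0$.
Generators in the same class coincide, so each element of the set $S$ of steps has probability at least $1/(4|Q|)$.
By Schreier's lemma, $\langle S\rangle\cap\bar A$ is generated by $|Q|^2$ elements, and hence $\log|\langle S\rangle|\le C\Delta$.
Let $L$ be the image of $L_Z$, and choose $u\in S\cap\bar A$.
Then $L$ is generated by the elements $u^jxu^{-j}$ with $x\in Su^{-1}$.
The symmetric set $T=S^2S^{-2}\subseteq L$ contains $x$ and $uxu^{-1}$.
The element $y=uxu^{-1}x^{-1}$ lies in $\bar A$, so it commutes with $u$, and $u^jxu^{-j}=y^jx$.
Thus $T$ generates $L$.

Since $T$ meets every coset of $\bar A$, Schreier's lemma shows that $L\cap\bar A$ is generated by elements of $T^3$.
At most $C\Delta$ of these are needed, and each has order at most $R$, so $L$ has diameter at most $CR\Delta$ with respect to $T$.
For independent steps $s_1,\dots,s_4$, the law of $s_1s_2(s_3s_4)^{-1}$ gives mass at least $(4|Q|)^{-4}$ to each element of $T$.
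Its spectral gap on $L$ is therefore at least $k^{-o(1)}$.
Consequently, two steps of the walk multiply the squared $\ell^2$ norm of a function with sum zero on a coset of $L$ by at most $1-k^{-o(1)}$.
As $\log|L|\le C\Delta$, the lemma follows.
\end{proof}

We next show that the entropy of $\nu_m$ hardly depends on the generators.
The subgroups $B$ in the proof play the role of the multiples of an abelian group in \cite{HOT26}.
Let $h_m=\E\,\Ent(\nu_m)$, which is non-decreasing in $m$ and does not depend on $\bar Z$.

\begin{lemma}\label{lem:entropy}
For $m\le k^3$, we have $\E|\Ent(\nu_m)-h_m|\le C\Delta$.
\end{lemma}

\begin{proof}
A sample from $\nu_m$ has the form $Y=\sum_i\xi_ia_i$, where $\xi_i\in\Lambda$ is the sum of the coefficients $\varepsilon g$ over the steps with index $i$.
The vector $\xi$ is independent of the $a_i$.
Let $\xi'$ be an independent copy, and let $B(\xi,\xi')=\sum_i(\xi_i-\xi_i')A$.
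This subgroup depends only on the additive subgroup $J$ of $\Lambda\cong\Z^{|Q|}$ generated by the vectors $\xi_i-\xi_i'$, which have Euclidean length at most $2k^3$.
A maximal linearly independent subset of these vectors spans a lattice of covolume at most $(2k^3)^{|Q|}$, whereas $J$ has covolume at least $1$.
Hence $J$ is generated by at most $C|Q|\log k$ of the vectors.
It follows that $B(\xi,\xi')$ ranges over a deterministic family $\mathcal B$ with $\log|\mathcal B|\le C\Delta$.

Let $\Psi(\xi)=\E[\,|B(\xi,\xi')|^{-1}\mid\xi]$.
Given $\xi$ and $\xi'$, the element $\sum_i(\xi_i-\xi_i')a_i$ is uniform on $B(\xi,\xi')$, so $\E[\nu_m(Y)\mid\xi]=\Psi(\xi)$.
By Jensen's inequality, $h_m\ge-\E\log\Psi(\xi)$.
On the other hand, for every value of the $a_i$ and every $B\in\mathcal B$,
\[
(u_B*\nu_m)(Y)\ge\frac{\Pp(B(\xi,\xi')=B\mid\xi)}{|B|}.
\]
The average $\bar\nu$ of the measures $u_B*\nu_m$ over $\mathcal B$ thus satisfies $\bar\nu(Y)\ge\Psi(\xi)/|\mathcal B|$.
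By Gibbs' inequality, $\Ent(\nu_m)\le-\E\log\Psi(\xi)+\log|\mathcal B|\le h_m+C\Delta$.
This bound holds surely, and the lemma follows.
\end{proof}

We can now define
\[
\tau=\min\{m\ge0:h_m\ge h_{k^3}-\Delta^2\}.
\]
Relative entropy is at most the $\chi^2$ distance, so \eqref{eq:gap} gives $D_j\le|G|e^{-j/(kR^2)}$.
By \eqref{eq:sandwich}, it follows that $\Ent(\nu_{k^3})=\log|A_0|+O(\Delta)$.
Since $\Delta\to\infty$, Lemma~\ref{lem:entropy} shows that, with high probability,
\begin{equation}\label{eq:tau}
\log|A_0|-\Ent(\nu_{\tau-1})\ge\tfrac12\Delta^2\quad\text{if }\tau\ge1,\qquad\text{and}\qquad\log|A_0|-\Ent(\nu_\tau)\le2\Delta^2.
\end{equation}

For the lower bound, we need to control the variance of $\log\mu^{*j}$.
The following is a discrete-time version of the varentropy inequalities in \cite{PS25,BHS26}, which develop the method of Salez \cite{S24}.

\begin{lemma}\label{lem:varentropy}
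If $X$ has law $\mu^{*j}$, then $\Var\bigl(\log\mu^{*j}(X)\bigr)\le(2+b\log k)\,j\,(D_{j-1}-D_j)$.
\end{lemma}

\begin{proof}
Write $X=X_1+\dots+X_j$, where the $X_i$ are independent with law $\mu$, and let
\[
F=\log\frac{\mu^{*(j-1)}(X-X_j)}{\mu^{*j}(X)}.
\]
The numerator does not involve $X_j$, so, by the Efron--Stein inequality \cite[Theorem~3.1]{BLM13} and symmetry, the variance is at most $j\,\E F^2$.
We have $\E F=D_{j-1}-D_j$ and $\E e^{-F}\le1$.
Moreover, $F\le-\log\mu(X_j)\le\beta$, where $\beta=b\log k$.
It remains to apply the inequality $x^2\le(2+\beta)(e^{-x}-1+x)$, which holds for $x\le\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:virtual}(ii)]
Fix $\delta\in(0,1/4)$, and let $j_0=\lceil(1-2\delta)(\tau-1)/b\rceil$ and $j_1=\lfloor(1-\delta)(\tau-1)/b\rfloor$.
By \eqref{eq:sandwich} and \eqref{eq:tau}, we have $k^2\ge D_{j_0}\ge D_{j_1}\ge\Delta^2/3$.
Hence some $j\in(j_0,j_1]$ satisfies
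\[
\log\frac{D_{j-1}}{D_j}\le\frac{2\log k}{j_1-j_0}\le\frac{C\log k}{\delta j}=o(1).
\]
For this $j$, the variance in Lemma~\ref{lem:varentropy} is at most $C\Delta D_j/\delta=o(D_j^2)$.
By Chebyshev's inequality, $\mu^{*j}$ gives mass $1-o(1)$ to the set $S_0$ on which it is at least $e^{D_j/2}/|A_0|$, and $|S_0|\le|A_0|e^{-\Delta^2/6}$.

If $m_c\le j$ for all $c$, then $\mu^{*j}$ is a mixture of translates of $\mu_\bfm$, so $\mu_\bfm$ gives mass at least $\mu^{*j}(S_0)$ to some translate of $S_0$.
By \eqref{eq:counts}, with probability $1-o(1)$, no colour is used more than $j$ times by time $(1-3\delta)\tau$.
There are at most $(j+1)^b|Q|\le e^{C\Delta}$ choices for $\bfm$ and the final coset.
The union of the corresponding right translates of $S_0$ has size $o(|A_0|)$, and $A_0\le L_Z$.
Thus the walk is confined until time $(1-3\delta)\tau$.
\end{proof}

For the upper bound, the gap in \eqref{eq:gap} is too small to remove a deficit of order $\Delta^2$ in $o(k)$ steps.
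We therefore show that the slowest characters all factor through one quotient, on which the walk can be analysed directly.

Fix $\varepsilon\in(0,1/100)$, and let $\kappa=k-k^{3\varepsilon}$.
Among the additive subgroups of finite index in $\Lambda$, choose $I$ to maximise $[A:IA]\,[\Lambda:I]^{-\kappa}$.
Here $IA$ is the subgroup generated by the elements $\eta a$ with $\eta\in I$ and $a\in A$.
Let $B=IA$ and $v=[\Lambda:I]$.
Comparison with $\Lambda$ gives $v\le|G|^{1/\kappa}=k^{o(1)}$.

\begin{lemma}\label{lem:slow}
With high probability, the following hold:
\begin{enumerate}
\item[(i)] $\log|A_0|\ge\log|B|+\kappa\log v-\log k$;
\item[(ii)] every character $\chi$ of $A$ that is non-trivial on $B$ satisfies $\En(\chi)\ge k^{\varepsilon-1}$, and hence $B\le A_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J\in\{\Lambda,I\}$, and let $\psi$ be a character of $JA$.
The pairing $(\eta,a)\mapsto\psi(\eta a)$ on $J\times A$ has a left kernel $J_\psi$ and a right kernel $A_\psi$ of the same index $j(\psi)$, and $\psi$ is trivial on $J_\psi A$.
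The group $J\cong\Z^{|Q|}$ has at most $j^{|Q|}$ subgroups of index $j$.
By the choice of $I$, the number of characters with $j(\psi)=j$ is therefore at most
\[
j^{|Q|+\kappa}\,[A:B]\,v^{-\kappa}\quad\text{if }J=\Lambda,\qquad\text{and}\qquad j^{|Q|+\kappa}\quad\text{if }J=I.
\]

A character $\chi$ of $A$ is trivial on $A_0$ exactly when the $a_i$ in each class are congruent modulo $A_\chi$.
This has probability $j(\chi)^{|Q|-k}$, so
\[
\E\,[A:A_0]\le[A:B]\,v^{-\kappa}\sum_{j\ge1}j^{2|Q|-k^{3\varepsilon}}\le2\,[A:B]\,v^{-\kappa}.
\]
Part~(i) follows from Markov's inequality.

Suppose that $w(\chi)\le k^{2\varepsilon}$ and that $\psi=\chi|_B$ is non-trivial, so that $j(\psi)\ge2$.
After some $\lfloor k^{2\varepsilon}\rfloor$ indices are removed, the $a_i$ in each class are congruent modulo $A_\chi$, and hence modulo $A_\psi$.
By a union bound over $\psi$ and the removed indices, this happens with probability at most
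\[
k^{k^{2\varepsilon}}\sum_{j\ge2}j^{|Q|+\kappa}\,j^{|Q|+k^{2\varepsilon}-k}\to0.
\]
Together with \eqref{eq:gap}, this proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:virtual}(i)]
Fix $\delta\in(0,1)$, take $\varepsilon=\delta/100$, and work on the events of \eqref{eq:tau} and Lemma~\ref{lem:slow}.
Let $m=\max\{\tau,\lceil\delta k\rceil\}$, and let $j=j_1+j_2$, where $j_1=\lceil(1+\delta)m/b\rceil$ and $j_2=\lceil\delta m/b\rceil$.
We will show that $\mu^{*j}$ is close to the uniform measure on its coset of $A_0$.

\textit{Mixing along $B$.}
By \eqref{eq:sandwich} and \eqref{eq:tau}, we have $D_{j_1}\le3\Delta^2$.
Let $f=|A_0|\mu^{*j_1}$.
Under $\mu^{*j_1}$, the function $\log f$ has mean $D_{j_1}$, and its negative part has mean at most $1$.
By Markov's inequality, the restriction $\alpha$ of $\mu^{*j_1}$ to $\{f\le e^{\Delta^3}\}$ has mass at least $1-4/\Delta$.
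Plancherel's formula on $A_0$ and Lemma~\ref{lem:slow}(ii) give
\[
\bigl\|(\alpha-u_B*\alpha)*\mu^{*j_2}\bigr\|_1^2\le\exp\bigl(\Delta^3-j_2k^{\varepsilon-1}\bigr)\to0,
\]
since $j_2\ge k^{1-o(1)}$.
Hence $\|\mu^{*j}-u_B*\mu^{*j}\|_{\TV}\to0$.

\textit{Mixing modulo $B$.}
In the notation of Lemma~\ref{lem:entropy}, the coset $Y+B$ is determined by the classes of the $\xi_i$ modulo $I$, which are identically distributed.
Hence $\Ent(\nu_m)\le\log|B|+k\,\Ent(\xi_1\bmod I)$.
By \eqref{eq:tau} and Lemma~\ref{lem:slow}(i), it follows that
\[
\log v-\Ent(\xi_1\bmod I)\le\frac{k^{3\varepsilon}\log v+3\Delta^2}k\le k^{4\varepsilon-1}.
\]
Let $\theta$ be a non-trivial character of $\Lambda/I$, and let $\gamma_\theta=|Q|^{-1}\sum_{g\in Q}(1-\re\theta(g))$.
By Pinsker's inequality, $|\E\,\theta(\xi_1)|^2\le2k^{4\varepsilon-1}$.
On the other hand, $\xi_1$ is a sum of $m$ independent terms, so $|\E\,\theta(\xi_1)|\ge(1-\gamma_\theta/k)^m$.
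Therefore
\[
\gamma_\theta\ge(1-5\varepsilon)\frac{k\log k}{2m}.
\]

If $\chi$ is trivial on $B$, then its patterns are characters of $\Lambda/I$.
We apply the last bound to the ratios $\theta_i/\theta_{i'}$ in \eqref{eq:energy}.
Since $j\ge(1+2\delta)m/b$ and $k_r\sim k/|Q|$, we obtain
\[
j\,\En(\chi)\ge(1+\delta)\log k\sum_{r\in Q}\frac{P_r}{2k_r}.
\]
By \eqref{eq:pairs}, we have $P_r/(2k_r)\ge(1-o(1))w_r$ if $w_r\le k^{3/4}$, and $P_r/(2k_r)\ge w_r/2$ always.
The restriction of $\chi$ to $A_0$ is determined by the indices whose pattern is not the chosen one in their class, together with the ratios of their patterns to that one.
In the class $C_r$, there are at most $\binom k{w_r}v^{w_r}$ choices for these data.
Summing over the non-trivial characters of $A_0/B$, we get
\[
\sum_{\chi}|\widehat\mu(\chi)|^{2j}\le\Biggl(1+\sum_{1\le w\le k^{3/4}}\bigl(vk^{-\delta/2}\bigr)^w+\sum_{w>k^{3/4}}\bigl(evk^{-1/4}\bigr)^w\Biggr)^{|Q|}-1\to0,
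\]
because $v$ and $|Q|$ are $k^{o(1)}$.
Together with the previous step, this gives $\|\mu^{*j}-u_{A_0}*\mu^{*j}\|_{\TV}\to0$.

\textit{Conclusion.}
Let $m'=\lceil(1+3\delta)m\rceil$.
By \eqref{eq:counts}, with probability $1-o(1)$, every colour is used at least $j$ times in $m'$ steps, and then $\mu_\bfm$ is a mixture of translates of $\mu^{*j}$.
Hence $\|q_{Z,m'}-u_{A_0}*q_{Z,m'}\|_{\TV}\to0$.
By Lemma~\ref{lem:top} and \eqref{eq:quotient}, we conclude that $d_Z(m')\inP0$.
As $m'\le(1+5\delta)\tau+5\delta k$ for large $k$ and $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In this section, we assemble the results above.
We first explain how to pass from discrete to continuous time.
Let $\Pi_t$ be a Poisson random variable with mean $t$, and suppose that $\tau\to\infty$.
If the walk is confined until time $(1-\delta)\tau$ for every $\delta>0$, then the concentration of $\Pi_t$ gives $d_Z((1-\delta)\tau)\inP1$ in both discrete and continuous time.
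For the upper bound, if the period is $p$, then
\begin{equation}\label{eq:poisson}
\|p_{z,t}-u_{\langle z\rangle}\|_{\TV}\le\Pp(\Pi_t<m)+\|q_{z,m}-u_{L_z}*q_{z,m}\|_{\TV}+(p-1)e^{-8t/p^2},
\end{equation}
where the last term bounds the distance of $\Pi_t\bmod p$ from the uniform distribution.
This term is controlled by the following lemma.

\begin{lemma}\label{lem:period}
If $\ell=o(k\log k)$, then the period is less than $k^{1/4}$ with high probability.
\end{lemma}

\begin{proof}
If the period is $p$, then some homomorphism $\langle Z\rangle\to\Z/p\Z$ maps every $Z_i$ to $1$.
Let $\beta_p$ be the probability that such a homomorphism exists.
Multiplying $Z_2,\dots,Z_k$ by fixed powers of $Z_1$ preserves both $\langle Z\rangle$ and the law of $Z$.
Hence the expected number of homomorphisms that map $Z_1$ to $1$ is $p^{k-1}\beta_p$.
There are at most $n$ homomorphisms, so $\sum_{p\ge k^{1/4}}\beta_p\le n\sum_{p\ge k^{1/4}}p^{1-k}\to0$.
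\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
The function $a\mapsto a/\log(2+k/a)$ is increasing, so $t_\circ\le\ell/\log(2+k/\ell)$ for large $n$, which is $o(k)$ if $k/\ell\to\infty$.
Under the hypotheses of the theorem, $t_\circ\to\infty$ and $k\to\infty$.
A walk that is not ergodic stays at distance at least $1/2$ from $u_G$ in discrete time.
Hence Lemma~\ref{lem:upper} gives ergodicity with high probability, as well as the upper bound in discrete time, and \eqref{eq:poisson} gives the upper bound in continuous time.
By Lemma~\ref{lem:ball}(i), the walk is confined until time $(1-\delta)t_\circ$, which proves the lower bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that every subsequence has a further subsequence along which cutoff holds, at a common time for the discrete-time and continuous-time walks.
Indeed, this time must then be asymptotic to a median of $\min\{m:d_Z(m)\le1/2\}$, computed in discrete time, and cutoff at the median follows for the whole sequence.
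By Theorem~\ref{thm:time}, we may therefore assume that $\liminf t_\circ/k>0$.
In particular, $k=O(\ell)$.

Let $N$ be given by Proposition~\ref{prop:reduction}.
The group $G/N'$, with its abelian normal subgroup $N/N'$, satisfies \eqref{eq:virtual}, and we let $\tau$ be the time provided by Proposition~\ref{prop:virtual}.
By \eqref{eq:quotient}, the discrete-time walk on $G$ satisfies
\begin{equation}\label{eq:final}
d_Z\bigl((1+\delta)\tau+\delta k\bigr)\inP0\qquad\text{for every fixed }\delta>0.
\end{equation}

We claim that $\liminf\tau/k>0$.
Otherwise, along a subsequence, \eqref{eq:final} gives $d_Z(m)\inP0$ for some $m=o(k)$.
Let $Z^-=(Z_1,\dots,Z_{k-1})$.
With probability $1-o(1)$, the first $m$ steps avoid the index $k$, and the walk then lies in $Z_1^mL_{Z^-}$.
Hence, with high probability, $L_{Z^-}=L_Z$, and in particular $Z_kZ_1^{-1}\in L_{Z^-}$.
Given $Z^-$, the latter event has probability $1/[G:L_{Z^-}]$, so $L_Z=G$ with high probability.
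Thus $\|q_{Z,m}-u_G\|_{\TV}\inP0$.
Since $m=o(t_\circ)$, this contradicts Lemma~\ref{lem:ball}(ii), and the claim follows.

Now \eqref{eq:final} is the upper bound for cutoff at time $\tau$ in discrete time.
It extends to continuous time by \eqref{eq:poisson} and Lemma~\ref{lem:period}.
By Proposition~\ref{prop:virtual}(ii), the lower bound holds on $G/N'$ in both cases, and projection does not increase the distance from equilibrium.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Condition \eqref{eq:range} holds, so we need only check ergodicity, which is a standard estimate.
The group $L_Z$ contains the $k-1$ independent uniform elements $Z_iZ_1^{-1}$ with $i\ge2$.
If a uniform element is adjoined to a subgroup of index $j$, then the index is unchanged with probability $1/j$, and is at most $j/2$ otherwise.
The new index minus one therefore has mean at most $(j-1)/2$.
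Hence $\Pp(L_Z\ne G)\le n\,2^{1-k}\to0$.
\end{proof}

Finally, we construct the example.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $F_0$ be the free group of rank $k$, let $F_{i+1}$ be generated by the squares of the elements of $F_i$, and let $G=F_0/F_3$.
By Schreier's index formula,
\[
M=[F_0:F_2]=2^{k+1+(k-1)2^k}\qquad\text{and}\qquad n=M\,2^{1+(k-1)M},
\]
so $k\sim\log_2\log\log n$.
The group $G$ is a $2$-group with Frattini quotient $F_0/F_1\cong(\Z/2\Z)^k$.
Hence $Z$ generates $G$ with probability $\prod_{i\le k}(1-2^{-i})>1/4$.
On this event, $d_Z(M)=1-o(1)$, since $|V_Z(2M)|\le2(2k)^{2M}=o(n)$.

With probability at least $2^{-16}$, the image of $\langle Z\rangle$ in $F_0/F_1$ has order at most $2^{k-4}$.
On this event, by Schreier's lemma, its image in $F_0/F_2$ has order $M_1\le2^k\,2^{k2^{k-4}}\le M^{1/15}$ for large $k$.
The intersection of $\langle Z\rangle$ with $F_2/F_3$ is an elementary abelian $2$-group, generated by at most $kM_1$ words of length at most $2M_1$.
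Thus $\log|\langle Z\rangle|\le CkM_1$, and $\langle Z\rangle$ has diameter at most $CkM_1^2$.
By the bound quoted before Lemma~\ref{lem:top}, the spectral gap is at least $1/(Ck^3M_1^4)$.
Since $k^4M_1^5=o(\sqrt M)$, it follows that $d_Z(\sqrt M)=o(1)$ on this event.
A deterministic cutoff time would have to be both at least $(1-o(1))M$ and at most $(1+o(1))\sqrt M$, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD85}
D.~Aldous and P.~Diaconis, \emph{Shuffling cards and stopping times}, Technical report, Department of Statistics, Stanford University, 1985.

\bibitem{AD86}
D.~Aldous and P.~Diaconis, \emph{Shuffling cards and stopping times}, Amer. Math. Monthly \textbf{93} (1986), 333--348.

\bibitem{BHS26}
G.~Blachar, J.~Hermon, and J.~Salez, \emph{Cutoff on abelian groups}, arXiv:2611.23180.

\bibitem{BLM13}
S.~Boucheron, G.~Lugosi, and P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

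\bibitem{CD89}
A.~Chermak and A.~Delgado, \emph{A measuring argument for finite groups}, Proc. Amer. Math. Soc. \textbf{107} (1989), 907--914.

\bibitem{Col07}
M.~J. Collins, \emph{On Jordan's theorem for complex linear groups}, J. Group Theory \textbf{10} (2007), 411--423.

\bibitem{DSC93}
P.~Diaconis and L.~Saloff-Coste, \emph{Comparison techniques for random walk on finite groups}, Ann. Probab. \textbf{21} (1993), 2131--2156.

\bibitem{DS81}
P.~Diaconis and M.~Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete \textbf{57} (1981), 159--179.

\bibitem{DH96}
C.~Dou and M.~Hildebrand, \emph{Enumeration and random random walks on finite groups}, Ann. Probab. \textbf{24} (1996), 987--1000.

\bibitem{HH24}
J.~Hermon and X.~Huang, \emph{Cutoff for random Cayley graphs of nilpotent groups}, arXiv:2403.12355.

\bibitem{HHS26}
J.~Hermon, X.~Huang, and J.~Salez, \emph{Cutoff for random walks on nilpotent groups}, arXiv:2610.35561.

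\bibitem{HOT19}
J.~Hermon and S.~Olesker-Taylor, \emph{Cutoff for random walks on upper triangular matrices}, arXiv:1911.02974.

\bibitem{HOT26}
J.~Hermon and S.~Olesker-Taylor, \emph{Cutoff for almost all random walks on abelian groups}, arXiv:2102.02809.

\bibitem{HR25}
X.~Huang and R.~Rao, \emph{Cutoff for random walks on dihedral groups}, arXiv:2510.19942.

\bibitem{Isa76}
I.~M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, 1976.

\bibitem{Jez26}
U.~Jezernik, \emph{Representation and abelianization growth, particularly along expanding sequences}, arXiv:2610.37399.

\bibitem{KW82}
D.~J. Kleitman and K.~J. Winston, \emph{On the number of graphs without $4$-cycles}, Discrete Math. \textbf{41} (1982), 167--172.

\bibitem{LP17}
D.~A. Levin and Y.~Peres, \emph{Markov Chains and Mixing Times}, second edition, American Mathematical Society, 2017.

\bibitem{PS25}
F.~Pedrotti and J.~Salez, \emph{A new cutoff criterion for non-negatively curved chains}, preprint, 2025.

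\bibitem{R96}
Y.~Roichman, \emph{On random random walks}, Ann. Probab. \textbf{24} (1996), 1001--1011.

\bibitem{Sab21}
L.~Sabatini, \emph{The growth of abelian sections}, arXiv:2106.04472.

\bibitem{S24}
J.~Salez, \emph{Cutoff for non-negatively curved Markov chains}, arXiv:2102.05597.

\bibitem{Wil97}
D.~B. Wilson, \emph{Random random walks on $\Z_2^d$}, Probab. Theory Related Fields \textbf{108} (1997), 441--457.

\bibitem{Zhu26}
H.~Zhu, \emph{Cutoff for random Cayley graphs of finite groups}, arXiv:2610.41347.

\end{thebibliography}

\end{document}
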